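\documentclass[10pt]{article}
\usepackage{a4wide}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}

\newenvironment{proof}{\vspace{1ex}\noindent{\bf Proof:}}{\hspace*{\fill}$\blacksquare$\vspace{1ex}}
\newenvironment{proofof}[1]{\vspace{1ex}\noindent{\bf Proof of #1:}}{\hspace*{\fill}$\blacksquare$\vspace{1ex}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Pee}{\mathbb{P}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\bPC}{b_{\mathrm{PC}}}
\newcommand{\ch}[1]{{\bf(ch-#1)}}
\newcommand{\key}[1]{{\bf(key-#1)}}
\DeclareMathOperator{\temp}{temp}

\title{Erd\H{o}s's probabilistic intuition for arbitrary Maker-Breaker games}
\author{Claude}
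\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Erd\H{o}s's probabilistic intuition predicts that the threshold bias of a
Maker-Breaker game is about $1/p_c$, where $p_c$ is the density at which a random
subset of the board becomes likely to contain a winning set. We prove that one half
of this prediction holds for every game, up to a power of $\ln\ln N$: on a board with
$N$ elements, the threshold bias is at most $(\ln\ln N)^{3+o(1)}/p_c$. The
Erd\H{o}s--Selfridge--Beck criterion and the Kahn--Kalai theorem together give a
factor of order $\ln N$ here, and the other half of the prediction is known to be
false. It follows that a player who starts and claims $(\ln\ln N)^{3+o(1)}$ elements
for each element of his opponent can achieve any increasing property that holds for
at least half of all subsets of the board. We also show that a small expectation
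threshold gives no such guarantee. The same construction disproves Nenadov's
conjecture that the expectation threshold determines the order of the threshold bias
in Picker-Chooser games.
\end{abstract}

\section{Introduction}

Fix a set $X$ with $N$ elements, called the {\em board}, and a family
$\Fcal\subseteq 2^X$ of {\em winning sets}. We always take $\Fcal$ to be
{\em increasing} (closed under taking supersets) and {\em non-trivial}
($\emptyset\notin\Fcal$ and $X\in\Fcal$). In each round of the
{\em $(a:b)$ Maker-Breaker game} on $\Fcal$, Breaker claims $b$ free elements of $X$
and then Maker claims $a$ of them, until the board is exhausted. Maker wins if his
final set lies in $\Fcal$, and Breaker wins if it does not. The {\em threshold bias}
$b(\Fcal)$ is the least $b\geq 1$ for which Breaker wins the $(1:b)$ game.

Let $\mu_p$ be the law of the random subset of $X$ that contains each element
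independently with probability $p$, and define the {\em threshold} $p_c(\Fcal)$ by
$\mu_{p_c}(\Fcal)=1/2$. If both players moved at random, the $(1:b)$ game would change
hands around $b=1/p_c$. {\em Erd\H{o}s's probabilistic intuition}, which originates
in the work of Chv\'atal and Erd\H{o}s~\cite{CE}, is the observation that perfect
play often leads to the same answer. It is asymptotically exact for the connectivity
game~\cite{CE,GS} and the Hamilton cycle game~\cite{Kriv} on the complete graph, and
for the same games on sufficiently dense Erd\H{o}s--R\'enyi graphs~\cite{FGKN}. Many
further instances can be found in~\cite{BeckBook}. Beveridge, Dudek, Frieze, M\"uller
and Stojakovi\'c~\cite{BDFMS}, who solved several unbiased games on the random
geometric graph, point out that the intuition has never been turned into a precise
statement. They also ask about biased games and about other geometric boards.

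Here we ask how much of the intuition is true with no assumption on the game or on
the board. A lower bound on $b(\Fcal)$ of order $1/p_c$ is impossible: the triangle
game on $K_n$ has threshold bias $\Theta(\sqrt n)$~\cite{CE}, whereas
$1/p_c=\Theta(n)$. The question is therefore whether a perfect Maker can ever do much
{\em better} than a random one.

The standard general tool on Breaker's side is a first moment criterion. Call $\Fcal$
{\em $q$-small} if there is a $\Gcal\subseteq 2^X$ with
$\sum_{A\in\Gcal}q^{|A|}\leq 1/2$ such that every member of $\Fcal$ contains a member
of $\Gcal$. The largest such $q$ is the {\em expectation threshold} $q(\Fcal)$.
Beck's biased form~\cite{Beck82} of the Erd\H{o}s--Selfridge theorem~\cite{ES} gives
$b(\Fcal)\leq 1/q(\Fcal)$. Together with the Kahn--Kalai conjecture~\cite{KK}, proved
by Park and Pham~\cite{PP}, this yields
\begin{equation}\label{eq:old}
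b(\Fcal)=O\left(\frac{\ln (2\ell)}{p_c(\Fcal)}\right),
\end{equation}
where $\ell\leq N$ is the largest size of a minimal winning set. We know of no better
general bound. For spanning properties of graphs the numerator has order $\ln N$, and
no first moment argument can remove it, since for connectivity $p_c/q$ really is of
that order.

Our main result reduces the factor $\ln N$ exponentially. Throughout, $N\geq 20$ and
\[
\kappa(N):=C\,(\ln\ln N)^3\,\ln\ln\ln N,
\]
where $C$ is a sufficiently large absolute constant.

\begin{theorem}\label{thm:main}
Every non-trivial increasing family $\Fcal$ on a board with $N$ elements satisfies
\[
b(\Fcal)\leq\frac{\kappa(N)}{p_c(\Fcal)}.
\]
\end{theorem}

This is a criterion of Erd\H{o}s--Selfridge type in which the expected number of
winning sets is replaced by the probability that there is one. The connectivity game
shows that it is best possible up to the factor $\kappa(N)$. We have not been able to
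decide whether this factor can be replaced by a constant.

Because the board is arbitrary, the theorem applies to every host graph, for instance
to a geometric graph in any dimension and any norm. There it turns a strategy for
Maker into a statement about percolation. Let $G_p$ be the random spanning subgraph
of $G$ that keeps each edge independently with probability $p$.

\begin{corollary}\label{cor:perc}
Let $G$ be a graph with $N$ edges, and let $\Pcal$ be an increasing graph property.
Suppose that Maker can build a graph with property $\Pcal$ in the $(1:b)$ game on
$E(G)$. Then, for every positive integer $k$ and $p=\min\{1,k\kappa(N)/b\}$, the graph
$G_p$ has $\Pcal$ with probability at least $1-2^{-k}$.
\end{corollary}

Exchanging the roles of the players gives a winning criterion for Maker when the bias
is in his favour.

\begin{corollary}\label{cor:half}
If $\Fcal$ contains at least half of all subsets of $X$, then Maker, moving first,
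wins the $(a:1)$ game on $\Fcal$ for every $a\geq 2\kappa(N)$.
\end{corollary}

The closest earlier results concern other rules of play. Peres, Schramm, Sheffield
and Wilson~\cite{PSSW} showed that the intuition is exact if a coin decides who makes
each move. In the {\em Picker-Chooser} (or Waiter-Client) game with bias $b$, Picker
repeatedly offers $b$ free elements, Chooser keeps one of them, and the others are
discarded. Play stops when fewer than $b$ free elements remain, and Picker wins if
Chooser's set lies in $\Fcal$. Let $\bPC(\Fcal)$ be the largest bias with which Picker
wins. Nenadov~\cite{Nen} recently proved that $\bPC(\Fcal)\geq 1/(128\,p_c(\Fcal))$
for every $\Fcal$. He noted that $\bPC(\Fcal)<1/q(\Fcal)$, and
conjectured~\cite[Conjecture~1.5]{Nen} that $\bPC(\Fcal)\geq\alpha/q(\Fcal)$ for an
absolute constant $\alpha>0$.

Our second theorem shows that the expectation threshold cannot take the place of the
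threshold, either in Nenadov's theorem or in Corollary~\ref{cor:half}.

\begin{theorem}\label{thm:keys}
Let $m\geq 64$ and $z\geq m^{20m}$ be integers, and let $N=z^3$. There is a
non-trivial increasing family $\Fcal$ on $N$ elements with $q(\Fcal)\leq 3/m$ such that
\begin{enumerate}[(i)]
\item Chooser wins the Picker-Chooser game on $\Fcal$ with bias $2$;
\item Breaker wins the $(a:1)$ Maker-Breaker game on $\Fcal$ for every
$a\leq N^{1/(60m)}$, whoever starts.
\end{enumerate}
\end{theorem}

For $z=m^{20m}$ we have $\ln N/\ln\ln N\leq 60m$, which gives the following.

\begin{corollary}\label{cor:nenadov}
For infinitely many $N$ there is a family $\Fcal$ on $N$ elements with
\[
\bPC(\Fcal)=1\qquad\text{and}\qquad\frac{1}{q(\Fcal)}\geq\frac{\ln N}{180\ln\ln N}.
\]
In particular, Nenadov's conjecture is false.
\end{corollary}

By~\cite{Nen} and~\cite{PP}, the ratio of $1/q(\Fcal)$ to $\bPC(\Fcal)$ is always
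$O(\ln N)$. So the gap in Corollary~\ref{cor:nenadov} is within a factor
$O(\ln\ln N)$ of the largest possible.

\subsection{Overview}

Like the proofs in~\cite{ES,Beck82}, our proof of Theorem~\ref{thm:main} uses a
potential function. The natural candidate, which works in~\cite{PSSW} and~\cite{Nen},
is the probability that a random completion of the position is winning. In a
Maker-Breaker game, minimizing it greedily fails. This can already be seen in the box
game of~\cite{CE}, where Maker must claim an element from each of many disjoint boxes.
A greedy Breaker spends his whole turn on one box and so raises the influence of its
remaining elements. Maker then takes one of these and recovers more than he lost.

We therefore let Breaker keep a weight function on the completions in which Maker
does not win, and we measure its sensitivity to single elements by a
{\em temperature}. When Breaker claims an element, he averages the weight over that
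coordinate instead of conditioning on it. This never raises the temperature, and by
convexity it lowers the potential. Section~\ref{sec:prelim} introduces these notions.

Section~\ref{sec:chains} contains the two lemmas on which the strategy rests. The
{\em Cooling Lemma}~\ref{lem:cooling} deals with the case in which averaging no longer
helps. Breaker then looks at the completions whose weight has become very small. If
they carry little mass he deletes them, which lowers the temperature. If they carry a
lot of mass he scales them up, which pays for a higher temperature. The
{\em Repair Lemma}~\ref{lem:repair} absorbs a move of Maker. For both to work,
``very small'' has to be measured against suitable earlier versions of the weight.
Keeping $O(\ln\ln N)$ of them suffices, and this is the source of $\kappa(N)$.

Section~\ref{sec:MB} deduces Theorem~\ref{thm:main} and its corollaries.
Section~\ref{sec:keys} proves Theorem~\ref{thm:keys}. There a winning set consists of
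a {\em key} and a transversal of some boxes that depend on the key. Obtaining a key
takes so long that one of its boxes is lost in the meantime.
Section~\ref{sec:conclusion} lists some open questions.

\section{Preliminaries}\label{sec:prelim}

We allow Breaker to claim fewer than $b$ elements in a turn. This does not change the
winner. He can complete his turn arbitrarily and continue to regard the additional
elements as free, and if his strategy later asks for one of them he already owns it.

\subsection{Probabilistic preliminaries}

We need two standard facts. The second is the easy direction of the relation between
covers and spread measures, see Talagrand~\cite{Tal}.

\begin{lemma}\label{lem:sprinkle}
We have $\mu_{p_c/3}(\Fcal)\leq 1/4$. Moreover, $\mu_p(\Fcal)\geq 1-2^{-k}$ if $k$ is
a positive integer and $p\geq\min\{1,kp_c\}$.
\end{lemma}

\begin{proof}
The union of $k$ independent samples from $\mu_p$ has law $\mu_{p'}$ for some
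$p'\leq\min\{1,kp\}$, and it lies outside $\Fcal$ only if every sample does. So
$1-\mu_{\min\{1,kp\}}(\Fcal)\leq(1-\mu_p(\Fcal))^k$. Both claims follow, since
$1-2^{-1/3}<1/4$.
\end{proof}

\begin{lemma}\label{lem:spread}
If some random member $W$ of $\Fcal$ satisfies $\Pee(A\subseteq W)\leq q^{|A|}$ for
all $A\subseteq X$, then $q(\Fcal)\leq q$.
\end{lemma}

\begin{proof}
If every member of $\Fcal$ contains a member of $\Gcal$, then
$\sum_{A\in\Gcal}q^{|A|}\geq\sum_{A\in\Gcal}\Pee(A\subseteq W)\geq 1$.
\end{proof}

\subsection{Analytic preliminaries}

From here to the end of the proof of Theorem~\ref{thm:main} we fix $\Fcal$ and put
\[
p:=p_c(\Fcal)/3,\qquad L:=\max\{10,\lceil\log_2(3\log_2N)\rceil\},
\]
\[
\eta:=L^{-20},\qquad\lambda:=\ln(2e/\eta),\qquad c:=2\lambda L,\qquad
\tau:=4\cdot 2^{-2^L}.
\]
Note that $p\leq 1/3$, that $40\leq\lambda\leq 21\ln L\leq 5L$, and that $c\leq L^3$.

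A {\em weight} on $U\subseteq X$ is a function $\varphi:2^U\to[0,1]$. Expectations are
taken over a random set $W$ with law $\mu_p$ on the relevant ground set. Given
$y\in U$, we define three weights on $U\setminus\{y\}$ by
\[
\varphi^0(W):=\varphi(W),\qquad\varphi^1(W):=\varphi(W\cup\{y\}),\qquad
A_y\varphi:=(1-p)\varphi^0+p\varphi^1.
\]
The element $y$ to which the superscripts refer will be clear from the context. We set
\[
h_y(\varphi):=\Ee\left(\sqrt{\varphi^0}-\sqrt{\varphi^1}\right)^2,\qquad
\temp(\varphi):=\max_{y\in U}h_y(\varphi),
\]
with $\temp(\varphi):=0$ if $U$ is empty, and we call $\temp(\varphi)$ the
{\em temperature} of $\varphi$. Thus $h_y$ is a squared Hellinger distance, and for an
indicator function it is the influence of $y$. The function
$(s,t)\mapsto(\sqrt s-\sqrt t)^2$ is convex, so Jensen's inequality gives
\begin{equation}\label{eq:temp}
\temp(A_y\varphi)\leq\temp(\varphi).
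\end{equation}

Next we measure how far one weight falls short of another. For $r\in[0,1]$ let
\[
u(r):=\int_r^1\ln\frac{2e}{t+\eta}\,dt.
\]
Then $u(1)=0$, $1\leq-u'\leq\lambda$ and $u''(r)=1/(r+\eta)$. In particular
$u(r)\geq 1-r$. Also $2\leq u(0)\leq 3$, where the lower bound follows from Jensen's
inequality and the upper bound from dropping $\eta$. For weights $\varphi\leq\beta$
the {\em deficit} is
\[
D(\beta,\varphi):=\Ee\big[\beta\,u(\varphi/\beta)\big],
\]
with the convention $0/0=0$. We have $D(\beta,\beta)=0$, and the bounds on $u'$ give
\begin{equation}\label{eq:lip}
\Ee(\psi-\varphi)\leq D(\beta,\varphi)-D(\beta,\psi)\leq\lambda\,\Ee(\psi-\varphi)
\qquad\text{whenever }\varphi\leq\psi\leq\beta.
\end{equation}

Finally, define the $2$-Lipschitz function $\omega:[0,1]\to[0,1]$ by
\[
\omega(s):=\begin{cases}0&\text{if }s\leq\sqrt\eta,\\
2(s-\sqrt\eta)&\text{if }\sqrt\eta\leq s\leq 2\sqrt\eta,\\
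s&\text{if }s\geq 2\sqrt\eta.\end{cases}
\]
The {\em trimming} of $\varphi$ relative to $\beta$ is the weight
$\varphi^-:=\beta\,\omega\big(\sqrt{\varphi/\beta}\big)^2$. It satisfies
$\varphi^-\leq\varphi$, with equality wherever $\varphi\geq 4\eta\beta$. The next
lemma says that if averaging hardly reduces the deficit, then the trimming is hardly
hotter than $\beta$. Its proof is a short calculation, given in
Appendix~\ref{sec:app}.

\begin{lemma}\label{lem:trim}
Let $\varphi\leq\beta$ be weights on $U$, let $y\in U$, and put
$\Delta_y:=D(\beta,\varphi)-D(A_y\beta,A_y\varphi)$. Then $\Delta_y\geq 0$ and
\[
\sqrt{h_y(\varphi^-)}\leq\sqrt{h_y(\beta)}+\sqrt{32\Delta_y/p}.
\]
\end{lemma}

\section{The potential of a position}\label{sec:chains}

A {\em position} is a pair $(U,M)$, where $U$ is the set of free elements and $M$ is
the set of Maker's elements. A weight $\varphi$ on $U$ is {\em safe} if $\varphi(W)=0$
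whenever $M\cup W\in\Fcal$. A {\em chain} $\Ccal$ for the position consists of weights
$\beta_0,\dots,\beta_k$ on $U$ and numbers $\theta_0,\dots,\theta_k$ such that:
\begin{enumerate}
\item[\ch{1}] $1\leq k\leq L$;
\item[\ch{2}] $1=\beta_0\geq\beta_1\geq\dots\geq\beta_k$, and $\beta_k$ is safe;
\item[\ch{3}] $0=\theta_0\leq\theta_1\leq\dots\leq\theta_k$, and $\theta_k\geq\tau$;
\item[\ch{4}] $\temp(\beta_i)\leq\theta_i$ for every $i$.
\end{enumerate}
We write $\theta(\Ccal):=\theta_k$ and $D_i:=D(\beta_i,\beta_k)$. The {\em potential}
of the chain is
\[
\Phi(\Ccal):=\sum_{i=0}^{k-1}Q(D_i,\theta_{i+1}),\qquad\text{where}\quad
Q(d,t):=d+\sqrt{t(d+t)}.
\]
The function $Q$ is increasing in both arguments. For $d,\delta\geq 0$ and
$t\geq t'\geq 0$ it satisfies
\begin{align}
\delta\leq Q(d+\delta,t)-Q(d,t)&\leq\tfrac32\delta,\label{eq:Q1}\\
Q(d,t)-Q(d,t')&\geq\big(\sqrt t-\sqrt{t'}\big)\sqrt d,\label{eq:Q2}\\
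d\leq Q(d,t)&\leq d+t+\min\big\{d/2,\sqrt{td}\big\}.\label{eq:Q3}
\end{align}

Suppose that Breaker claims $y$. Let $A_y\Ccal$ be obtained by replacing every
$\beta_i$ with $A_y\beta_i$ and keeping the numbers $\theta_i$. The weight
$A_y\beta_k$ is safe because $\Fcal$ is increasing, so by~\eqref{eq:temp} this is a
chain for the new position. By Lemma~\ref{lem:trim}, none of the $D_i$ increases.

\subsection{The Cooling Lemma}

We will see in the next subsection that a move of Maker costs at most
$c\,\theta(\Ccal)$ in potential. Here we show that Breaker can earn this amount in
advance, up to a negligible error.

\begin{lemma}[Cooling Lemma]\label{lem:cooling}
Let $\Ccal$ be a chain for the current position. By claiming at most
$\lceil 512cL^2/p\rceil$ elements, Breaker can reach a position that has a chain
$\Ccal'$ with
\[
\Phi(\Ccal')+c\,\theta(\Ccal')\leq\Phi(\Ccal)+16cL^2\tau.
\]
\end{lemma}

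We first describe a single step.

\begin{lemma}\label{lem:step}
Let $\Ccal$ be a chain for $(U,M)$ with $\theta:=\theta(\Ccal)\geq 16L^2\tau$. Then at
least one of the following holds:
\begin{enumerate}[(a)]
\item some $y\in U$ has $\Phi(A_y\Ccal)\leq\Phi(\Ccal)-p\theta/(512L^2)$;
\item some chain $\Ccal'$ for $(U,M)$ has $\Phi(\Ccal')\leq\Phi(\Ccal)$ and
$\theta(\Ccal')\leq\theta/4$;
\item some chain $\Ccal'$ for $(U,M)$ has
$\Phi(\Ccal')+c\,\theta(\Ccal')\leq\Phi(\Ccal)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j$ be the largest index with $\sqrt{\theta_j}\leq j\sqrt\theta/(2L)$. The index
$0$ has this property and the index $k$ does not. Hence $j\leq k-1\leq L-1$ and
\begin{equation}\label{eq:gap}
\sqrt{\theta_j}\leq\frac{j}{2L}\sqrt\theta,\qquad
\sqrt{\theta_{j+1}}>\frac{j+1}{2L}\sqrt\theta.
\end{equation}
Write $\beta:=\beta_j$, $\varphi:=\beta_k$ and $d:=D_j=D(\beta,\varphi)$, and let
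$\Delta_y$ be as in Lemma~\ref{lem:trim}. If $\Delta_y\geq p\theta/(512L^2)$ for some
$y$, then (a) holds by~\eqref{eq:Q1}. So assume that $\Delta_y<p\theta/(512L^2)$ for
every $y\in U$. Put
\[
w:=\Ee\big[\varphi\,1_{\{\varphi\leq 4\eta\beta\}}\big],\qquad
R:=6\lambda L^2\leq 3L^4.
\]
In each of the two cases below, $\Ccal'$ consists of the weights
$\beta_0,\dots,\beta_j,\psi$ and the numbers $\theta_0,\dots,\theta_j,\theta'$, for
suitable $\psi$ and $\theta'$. The terms of $\Phi(\Ccal)$ with $i>j$, which are
non-negative, disappear.

\smallskip\noindent
{\bf Case 1:} $Rw\leq\sqrt{\theta d}$. Let $\psi$ be the trimming of $\varphi$
relative to $\beta$, and define $\theta'$ by
\[
\sqrt{\theta'}:=\frac{2j+1}{4L}\sqrt\theta.
\]
Since $\psi\leq\varphi$, the weight $\psi$ is safe and at most $\beta$. By
Lemma~\ref{lem:trim} and~\eqref{eq:gap},
\[
\sqrt{\temp(\psi)}\leq\sqrt{\theta_j}+\frac{\sqrt\theta}{4L}\leq\sqrt{\theta'}.
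\]
Moreover $\theta'\geq\theta_j$ and $\tau\leq\theta/(16L^2)\leq\theta'\leq\theta/4$.
So $\Ccal'$ is a chain.

By~\eqref{eq:Q2} and~\eqref{eq:gap}, replacing $\theta_{j+1}$ with $\theta'$ lowers
the term $Q(d,\theta_{j+1})$ by at least $\sqrt{\theta d}/(4L)$. Next we replace
$\varphi$ with $\psi$. As $\Ee(\varphi-\psi)\leq w$, it follows from~\eqref{eq:lip}
and~\eqref{eq:Q1} that each of the $j+1\leq L$ terms grows by at most
$\frac32\lambda w$. Therefore
\[
\Phi(\Ccal')-\Phi(\Ccal)\leq\tfrac32\lambda Lw-\frac{\sqrt{\theta d}}{4L}
=\frac{Rw-\sqrt{\theta d}}{4L}\leq 0,
\]
and (b) holds.

\smallskip\noindent
{\bf Case 2:} $Rw>\sqrt{\theta d}$. In particular $w>0$. Put
\[
\Lambda:=\frac{1}{4\eta}=\frac{L^{20}}{4},\qquad
\psi:=\min\{\beta,\Lambda\varphi\},\qquad\theta':=2\Lambda\theta.
\]
Then $\varphi\leq\psi\leq\beta$, and $\psi$ is safe because it vanishes wherever
$\varphi$ does. The inequality $|\min\{s,t\}-\min\{s',t'\}|\leq\max\{|s-s'|,|t-t'|\}$,
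applied to the square roots, gives
$\temp(\psi)\leq\temp(\beta)+\Lambda\temp(\varphi)\leq\theta'$. So $\Ccal'$ is a chain.

Wherever $\varphi\leq 4\eta\beta$ we have $\psi=\Lambda\varphi\leq\beta$ and
$u(\varphi/\beta)\geq 1/2$. Hence
\[
\Ee(\psi-\varphi)\geq(\Lambda-1)w\qquad\text{and}\qquad d\geq\Lambda w/2.
\]
The second inequality gives $R^2w^2>\theta d\geq\theta\Lambda w/2$, so that
$\theta'\leq 4R^2w$. We also have $\sqrt{\theta'd}\leq\sqrt{2\Lambda}\,Rw$.

By~\eqref{eq:lip}, the terms of the potential with $i<j$ do not increase, and
$D(\beta,\psi)\leq d-(\Lambda-1)w$. By~\eqref{eq:Q3}, the term with $i=j$ was at least
$d$ and is now at most $d-(\Lambda-1)w+\theta'+\sqrt{\theta'd}$. Thus
\begin{align*}
\Phi(\Ccal')+c\theta'-\Phi(\Ccal)
&\leq w\left(1-\Lambda+\sqrt{2\Lambda}\,R+4(c+1)R^2\right)\\
&\leq w\left(1-L^{20}/4+3L^{14}+72L^{11}\right)<0,
\end{align*}
since $L\geq 10$. So (c) holds.
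\end{proof}

\begin{proofof}{Lemma~\ref{lem:cooling}}
Breaker applies Lemma~\ref{lem:step} repeatedly. In case (a) he claims $y$ and passes
to $A_y\Ccal$. In cases (b) and (c) he only changes the chain. He stops as soon as he
has used (c), or the current chain has $\theta<16L^2\tau$, or he has claimed
$\lceil 512cL^2/p\rceil$ elements. Step (a) preserves $\theta$ and step (b) divides it
by at least $4$, so he does stop. Let $\Ccal'$ be the final chain.

No step increases the potential, so the required inequality is clear if he stops for
one of the first two reasons. Otherwise he has used only (a) and (b). Then
$\theta\geq\theta(\Ccal')$ throughout, and each of his claims has lowered the
potential by at least $p\,\theta(\Ccal')/(512L^2)$. The total decrease is at least
$c\,\theta(\Ccal')$.
\end{proofof}

\subsection{The Repair Lemma}

After a move of Maker, the last weight of the chain need not be safe any more.
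Deleting the offending completions costs little mass, but it can raise the temperature
a great deal. Breaker prevents this with a few claims.

\begin{lemma}[Repair Lemma]\label{lem:repair}
Let $\Ccal$ be a chain for $(U,M)$, and suppose that Maker claims $x\in U$. By then
claiming at most $1/p$ elements, Breaker can reach a position that has a chain
$\Ccal'$ with
\[
\Phi(\Ccal')\leq\Phi(\Ccal)+c\,\theta(\Ccal).
\]
\end{lemma}

\begin{proof}
Write $\varphi:=\beta_k$ and $\theta:=\theta_k$. Call a set $W$ {\em lost} if
$M\cup\{x\}\cup W\in\Fcal$. Supersets of lost sets are lost. For
$Y\subseteq U\setminus\{x\}$, let $\varphi_Y$ be the weight obtained by applying $A_y$
to $\varphi$ for every $y\in Y\cup\{x\}$, and let
\[
f(Y):=\Ee\big[\varphi_Y(W)\,1_{\{W\text{ lost}\}}\big].
\]
If $W$ is lost then $\varphi(W\cup\{x\})=0$, because $\varphi$ is safe. Hence
$f(\emptyset)\leq h_x(\varphi)\leq\theta$. For $y\in U\setminus(Y\cup\{x\})$,
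separating the sets that contain $y$ from those that do not gives
\[
f(Y)-f(Y\cup\{y\})=p\,e_y,\qquad\text{where}\quad
e_y:=\Ee\big[\varphi_Y(W\cup\{y\})\,1_{\{W\text{ not lost},\ W\cup\{y\}\text{ lost}\}}\big].
\]

Breaker starts with $Y=\emptyset$. As long as some free $y$ has $e_y>\theta$, he
claims it and adds it to $Y$. Since $f\geq 0$, he makes at most $1/p$ claims. For the
final $Y$ let
\[
\psi(W):=\varphi_Y(W)\,1_{\{W\text{ not lost}\}}.
\]
This weight is safe in the new position, and $\Ee(\varphi_Y-\psi)\leq\theta$. To bound
$h_y(\psi)$ for a free $y$, we use $s\leq 2(\sqrt s-\sqrt t)^2+2t$ on those pairs
$W,W\cup\{y\}$ of which only the second set is lost. All other pairs contribute no
more to $h_y(\psi)$ than to $h_y(\varphi_Y)$. With~\eqref{eq:temp} we obtain
\[
h_y(\psi)\leq 2h_y(\varphi_Y)+2e_y\leq 4\theta.
\]

Now average all of $\beta_0,\dots,\beta_k$ over $Y\cup\{x\}$, and append
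$\beta_{k+1}:=\psi$ and $\theta_{k+1}:=4\theta$. The result satisfies \ch{2}--\ch{4}.
By Lemma~\ref{lem:trim} and~\eqref{eq:lip}, each of $D_0,\dots,D_{k-1}$ has grown by
at most $\lambda\theta$, and the new deficit $D_k$ is at most $\lambda\theta$.
By~\eqref{eq:Q1} and~\eqref{eq:Q3}, the potential has grown by at most
\begin{equation}\label{eq:append}
\tfrac32\lambda(L+1)\theta+4\theta.
\end{equation}

If $k=L$, we restore \ch{1} by removing $\beta_j$ and $\theta_j$ for one index
$1\leq j\leq L$. This replaces the two terms $Q(D_{j-1},\theta_j)+Q(D_j,\theta_{j+1})$
with $Q(D_{j-1},\theta_{j+1})$. Put $m_i:=1+D_i/(4\theta)\geq 1$. Since
$\theta_{j+1}\leq 4\theta$, the potential grows by at most
\begin{equation}\label{eq:merge}
\sqrt{4\theta(D_{j-1}+4\theta)}-D_j=4\theta\left(\sqrt{m_{j-1}}-m_j+1\right).
\end{equation}
If $m_j\geq\sqrt{m_{j-1}}$ for some $j$, we choose this $j$, and~\eqref{eq:merge} is at
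most $4\theta$. Otherwise $m_{L-1}\leq m_0^{2^{1-L}}$. As $D_0\leq u(0)\leq 3$ and
$\theta\geq\tau$, we have $m_0\leq 2^{2^L}$ and so $m_{L-1}\leq 4$. In this case we
choose $j=L$, and~\eqref{eq:merge} is at most $8\theta$.

Together with~\eqref{eq:append}, the total increase is at most
$\big(\frac32\lambda(L+1)+12\big)\theta\leq 2\lambda L\theta=c\theta$.
\end{proof}

\section{The Maker-Breaker game}\label{sec:MB}

\begin{proofof}{Theorem~\ref{thm:main}}
For the initial position $(X,\emptyset)$ take the chain with $k=1$ and $\theta_1=1$ in
which $\beta_1$ is the indicator function of $2^X\setminus\Fcal$. By
Lemma~\ref{lem:sprinkle} it has $D_0=u(0)\mu_p(\Fcal)\leq u(0)/4$. By~\eqref{eq:Q3}
and $u(0)\geq 2$, its potential is at most
\[
\tfrac38u(0)+1\leq u(0)-\tfrac14.
\]

In his first turn Breaker follows the Cooling Lemma. In each later turn he follows the
Repair Lemma and then the Cooling Lemma. He needs at most
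\[
\frac1p+\left\lceil\frac{512cL^2}{p}\right\rceil\leq\frac{1025\lambda L^3}{p}
\leq\frac{10^5L^3\ln L}{p_c(\Fcal)}
\]
claims per turn. This is at most $\kappa(N)/p_c(\Fcal)$ when $C$ is large enough.

One application of the Cooling Lemma, followed by a move of Maker and an application
of the Repair Lemma, increases the potential by at most $16cL^2\tau$. Maker makes at
most $N\leq 2^{2^L/3}$ moves, and
\[
N\cdot 16cL^2\tau\leq 64L^5\,2^{-\frac23 2^L}<\tfrac14.
\]
So after every move of Maker, the Repair Lemma provides a chain of potential less than
$u(0)$. If Maker's set were in $\Fcal$, every safe weight would vanish identically, and
every chain would have $\Phi\geq D_0=u(0)$. Hence Maker's set never lies in $\Fcal$.
\end{proofof}

\begin{proofof}{Corollary~\ref{cor:perc}}
Let $\Fcal$ consist of the edge sets of the spanning subgraphs of $G$ that have
$\Pcal$. We may assume that $\emptyset\notin\Fcal$. Since Maker wins,
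$b<b(\Fcal)\leq\kappa(N)/p_c(\Fcal)$. Now apply Lemma~\ref{lem:sprinkle}.
\end{proofof}

\begin{proofof}{Corollary~\ref{cor:half}}
The family $\Fcal^*:=\{S\subseteq X:X\setminus S\notin\Fcal\}$ is increasing and
non-trivial, and $\mu_{1/2}(\Fcal^*)=1-\mu_{1/2}(\Fcal)\leq 1/2$. So
$p_c(\Fcal^*)\geq 1/2$ and $b(\Fcal^*)\leq 2\kappa(N)\leq a$. Maker follows Breaker's
winning strategy for the $(1:a)$ game on $\Fcal^*$. His opponent's final set is then
not in $\Fcal^*$, which means that his own is in $\Fcal$.
\end{proofof}

\section{Games at the expectation threshold}\label{sec:keys}

The proof of Theorem~\ref{thm:keys} has a probabilistic part, in which we construct
the family, and a strategic part. Let $m,z$ and $N=|X|=z^3$ be as in the theorem, and
put
\[
s:=z^2,\qquad K:=m^s,\qquad\delta:=z^{-1/(4m)}\leq m^{-5},\qquad
n:=\left\lfloor\frac{\delta N}{2m}\right\rfloor.
\]

\subsection{Keys and boxes}

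\begin{lemma}\label{lem:keys}
There are $s$-element sets $S_1,\dots,S_K\subseteq X$, called {\em keys}, and for each
$i$ a collection of $n$ disjoint $m$-element subsets of $X$, called the {\em boxes} of
$S_i$, with the following properties. (Keys are counted by their indices.)
\begin{enumerate}
\item[\key{1}] Every $A\subseteq X$ is contained in at most $(2/m)^{|A|}K$ keys.
\item[\key{2}] If $|Y|\leq N/m^3$, then fewer than $z$ keys have at least $s/2$
elements in $Y$.
\item[\key{3}] If $|Z|\geq\delta N$, then fewer than $z$ keys have no box contained
in $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose each key uniformly at random. To obtain its boxes, draw $nm$ distinct elements
of $X$ uniformly at random, one after the other, and cut the sequence into $n$ blocks.
All these $2K$ experiments are independent.

For \key{1} we may assume that $1\leq t:=|A|\leq s$. Then $d:=(2/m)^tK$ is an integer,
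and $d\geq 2^s\geq 8$. A given key contains $A$ with probability at most
$(s/N)^t=z^{-t}$. So the probability that at least $d$ keys contain $A$ is at most
\[
\left(\frac{eKz^{-t}}{d}\right)^d=\left(e\Big(\frac{m}{2z}\Big)^t\right)^d
\leq z^{-td/2}\leq z^{-4t}.
\]
There are at most $z^{3t}$ sets of size $t$, so \key{1} fails with probability at most
$1/(z-1)$.

Fix $Y$ as in \key{2}. A given key has at least $s/2$ elements in $Y$ with probability
at most $2^sm^{-3s/2}$. The expected number of such keys is therefore at most
$(2/\sqrt m)^s\leq 4^{-s}$.

Fix $Z$ as in \key{3}. Since $nm\leq\delta N/2$, each box of a given key lies in $Z$
with probability at least $(\delta/2)^m$, whatever the earlier boxes are. Using
$n\geq\delta N/(4m)$ and $\delta^{m+1}\geq z^{-1/2}$, we get
\[
n(\delta/2)^m\geq\frac{z^{5/2}}{m2^{m+2}}\geq s\ln(4m).
\]
So the expected number of keys with no box in $Z$ is at most $K(4m)^{-s}=4^{-s}$.

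In both cases the keys behave independently, so the probability that there are $z$ or
more of the keys in question is at most $4^{-sz}=4^{-N}$. A union bound over $Y$ and
$Z$ shows that \key{2} or \key{3} fails with probability at most $2\cdot 2^{-N}$. Thus
all three properties hold with positive probability.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:keys}}

\begin{proofof}{Theorem~\ref{thm:keys}}
Take keys and boxes as in Lemma~\ref{lem:keys}. Let $\Fcal$ consist of all sets that,
for some $i$, contain $S_i$ and meet every box of $S_i$. This family is increasing and
non-trivial.

Choose a key $S$ uniformly at random, and let $V$ consist of one uniformly random
element from each of its boxes, chosen independently. Then $S\cup V\in\Fcal$. By
\key{1}, every $A\subseteq X$ satisfies
\[
\Pee(A\subseteq S\cup V)\leq\sum_{A'\subseteq A}\Pee(A'\subseteq S,\ A\setminus A'\subseteq V)
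\leq\sum_{A'\subseteq A}\Big(\frac2m\Big)^{|A'|}\Big(\frac1m\Big)^{|A\setminus A'|}
=\Big(\frac3m\Big)^{|A|}.
\]
So $q(\Fcal)\leq 3/m$ by Lemma~\ref{lem:spread}.

We begin by treating the two games together, with $a:=1$ in the Picker-Chooser game.
Let $Y$ be the current set of Chooser or Maker, and let $Z$ be the current set of
elements that have been discarded or claimed by Breaker. Each round adds $a$ elements
to $Y$ and one element to $Z$. The {\em opening} consists of the first
$\lfloor N/(am^3)\rfloor$ rounds. We have $a\leq N^{1/(60m)}=\delta^{-1/5}$, and hence
$2am^3\delta\leq 2m^3\delta^{4/5}\leq 1$. So at the end of the opening
$|Y|\leq N/m^3$ and $|Z|\geq\delta N$.

During the opening we {\em mark} a key as soon as a turn ends with at least $s/2$ of
its elements in $Y$. At the end of the opening we also mark every unmarked key that
has no box contained in $Z$. Then, however the game is played:
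\begin{itemize}
\item fewer than $2z$ keys are marked, by \key{2} and \key{3};
\item a key has at most $s/2+a$ elements in $Y$ at the moment when it is marked;
\item if the final set $Y$ lies in $\Fcal$ then it contains a marked key, since every
other key has a box disjoint from $Y$.
\end{itemize}

\smallskip\noindent
{\bf Proof of part (i):} Fix a strategy for Picker, and let Chooser decide each round
by a fair coin. When a key is marked, at least $s/2-1$ of its elements are outside $Y$.
Conditionally on the play so far, they all end up in $Y$ with probability at most
$2^{1-s/2}$. So Picker wins with probability at most $2z\cdot 2^{1-s/2}<1$. Hence
Picker has no winning strategy, and as the game is finite, Chooser has one.

\smallskip\noindent
{\bf Proof of part (ii):} If some marked key is disjoint from $Z$, Breaker claims a
free element of such a key. Otherwise he plays arbitrarily. Each marked key waits for
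fewer than $2z$ of his turns. While it waits, Maker owns at most $s/2+(2z+1)a$ of its
elements, and this is less than $s$ because $a\leq z/8$. So the free element that
Breaker needs always exists, and Maker completes no marked key.
\end{proofof}

\section{Conclusion and further work}\label{sec:conclusion}

We have shown that, in every Maker-Breaker game, a perfect Maker outperforms a random
one by at most a factor $(\ln\ln N)^{3+o(1)}$ in the bias. Combined with Nenadov's
theorem, this places the reciprocal of the threshold between two game thresholds:
\[
\frac{b(\Fcal)}{\kappa(N)}\leq\frac{1}{p_c(\Fcal)}\leq 128\,\bPC(\Fcal).
\]
A game in which Maker beats the intuition by a factor $t$ must therefore have a board
with at least $\exp\exp(t^{1/3-o(1)})$ elements. The size of the board enters our
proof only as a bound on the number of rounds, which in turn bounds the length of the
chains. We do not know whether it needs to enter at all.

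\begin{question}
Is $b(\Fcal)\,p_c(\Fcal)$ bounded by an absolute constant? In particular, does
Corollary~\ref{cor:half} hold with a constant bias?
\end{question}

For Picker-Chooser games, the largest possible ratio of $1/q(\Fcal)$ to $\bPC(\Fcal)$
is now known up to a factor $O(\ln\ln N)$. Our examples are random and have no
evident symmetry.

\begin{question}
Can this ratio be of order $\ln N$? Is it bounded for graph properties on $K_n$ that
are invariant under isomorphism?
\end{question}

\appendix

\section{The proof of Lemma~\ref{lem:trim}}\label{sec:app}

\begin{proofof}{Lemma~\ref{lem:trim}}
Fix $W\subseteq U\setminus\{y\}$ and evaluate all weights at $W$. For $i=0,1$ put
$r_i:=\varphi^i/\beta^i$ and $\omega_i:=\omega(\sqrt{r_i})$. Let
$v_0:=(1-p)\beta^0$, $v_1:=p\beta^1$ and
\[
J:=\min\{\beta^0,\beta^1\}\,(\omega_0-\omega_1)^2.
\]
Then $\Delta_y$ is the expectation of
\[
g:=v_0u(r_0)+v_1u(r_1)-(v_0+v_1)\,u\left(\frac{v_0r_0+v_1r_1}{v_0+v_1}\right),
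\]
and $g\geq 0$ because $u$ is convex.

We claim that $g\geq pJ/32$. We may assume that $J>0$. Then $\beta^0,\beta^1>0$ and
$r:=\max\{r_0,r_1\}\geq\eta$. Between $r_0$ and $r_1$ we have $u''\geq 1/(2r)$, so
$t\mapsto u(t)-t^2/(4r)$ is convex there. It follows that
\[
g\geq\frac{v_0v_1}{v_0+v_1}\cdot\frac{(r_0-r_1)^2}{4r}.
\]
The first factor is at least $p(1-p)\min\{\beta^0,\beta^1\}$. The second is at least
$(\sqrt{r_0}-\sqrt{r_1})^2/4\geq(\omega_0-\omega_1)^2/16$. Since $p\leq 1/2$, the
claim follows. Thus $\Ee J\leq 32\Delta_y/p$.

Finally, $\omega_0,\omega_1\in[0,1]$, and therefore
\[
\left|\omega_0\sqrt{\beta^0}-\omega_1\sqrt{\beta^1}\right|
\leq\left|\sqrt{\beta^0}-\sqrt{\beta^1}\right|+\sqrt J.
\]
The triangle inequality in $L^2(\mu_p)$ now gives
$\sqrt{h_y(\varphi^-)}\leq\sqrt{h_y(\beta)}+\sqrt{\Ee J}$, which proves the lemma.
\end{proofof}

\end{document}
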